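\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{thmAp}{Theorem A$'$}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\mv}{\mathsf M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title[Accessibility is open and real-analytically dense]{Accessibility is open and real-analytically dense\\ in partially hyperbolic dynamics}
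\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every accessible partially hyperbolic diffeomorphism is $C^1$-\emph{stably} accessible, and that every $C^2$ partially hyperbolic diffeomorphism becomes accessible after an arbitrarily small \emph{real-analytic} perturbation, which can be taken volume preserving or Hamiltonian. Nothing is assumed about the dimension, integrability, bunching or pinching of the center. As a corollary, robustly topologically mixing maps are dense among all real-analytic partially hyperbolic symplectomorphisms.

Openness follows from a theorem on groups generated by continuous flows, proved with dimension theory and local homology. Density follows from a second moment estimate for random paths whose orbits avoid the region where the perturbation is concentrated.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
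\tableofcontents

\section{Introduction}

Which conservative systems are transitive, or ergodic, in a way that survives perturbation? For symplectic maps, $C^1$-robust transitivity forces partial hyperbolicity \cite{HT}. In the converse direction the main tool is \emph{accessibility}: the possibility of joining any two points by stable and unstable arcs. An accessible volume preserving map is transitive \cite{Brin}, and it is ergodic if it is also $C^2$ and center bunched \cite{BW}. Pugh and Shub \cite{PS} conjectured that accessibility holds on an open and dense set of partially hyperbolic diffeomorphisms, conservative or not.

\medskip

A first difficulty is to decide whether accessibility is itself an open property. The strong foliations are not smooth, so the endpoint of a path depends only continuously on its parameters, and a continuous map can fill an open set unstably, as a Peano curve does. Openness is known when the strong bundles are smooth \cite{Sus,GPS}, when the center has dimension one, by Didier \cite{Did}, and when it has dimension two, by Avila and Viana \cite{AV}. It is conjectured in every dimension (see \cite[Section 1.3]{Ull} for a recent statement).

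A second difficulty is the regularity of the perturbations. Dolgopyat and Wilkinson \cite{DW} proved $C^1$-density of stable accessibility. Density in the $C^r$ topology was obtained for one-dimensional center in \cite{HHU,BHHTU}, for several classes with two-dimensional center in \cite{HS,AV,LP}, and by Leguil and Zhang \cite{LZ} for certain dynamically coherent, center bunched and strongly pinched maps with center of any dimension. These works use compactly supported perturbations. For one-dimensional center, real-analytic density is a recent theorem of Ures and Wang (as reported in \cite{FU}).

In the real-analytic symplectic category, Paradela \cite{Par} has used blenders to obtain robust topological mixing near direct products of an Anosov map and a map with a non-degenerate elliptic point, under domination and pinching conditions. This followed the smooth constructions of Nassiri and Pujals \cite{NP}. He asks whether the density of stable ergodicity proved in \cite{HS} holds with higher dimensional center, and whether it holds in the real-analytic topology.

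\medskip

In this paper we prove both the openness and the real-analytic density of accessibility for all partially hyperbolic diffeomorphisms. We first fix the terminology.

\subsection{Partial hyperbolicity and accessibility}
Throughout, $M$ is a closed connected smooth manifold of dimension $n$. A $C^1$ diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\neq0$, and a Riemannian metric such that
\[
\|Df\,v^s\|<1<\|Df\,v^u\|,\qquad \|Df\,v^s\|<\|Df\,v^c\|<\|Df\,v^u\|
\]
for all unit vectors $v^*\in E^*$ based at the same point. By \cite{Gou} it is equivalent to ask this of an iterate. The bundles $E^s,E^u$ are tangent to foliations $W^s_f,W^u_f$ whose leaves are $C^1$ and depend continuously on the point and on $f$ \cite{HPS}. A \emph{leg} is an arc in one of these leaves, and an \emph{$su$-path} is a finite concatenation of legs. The \emph{accessibility class} of $x$ is the set of endpoints of $su$-paths starting at $x$, and $f$ is \emph{accessible} if there is only one class. We call $f$ \emph{center bunched} if, for some metric as above, at every point
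\[
\max\{\|Df|_{E^s}\|,\|(Df|_{E^u})^{-1}\|\}\cdot\|Df|_{E^c}\|\cdot\|(Df|_{E^c})^{-1}\|<1 .
\]

\subsection{Real-analytic unfoldings}\label{sec:unf}
Suppose that $M$ is real-analytic, and embed it analytically in some $\R^D$ \cite{Mor}. To a function $K$ defined near $M$, with values in a suitable $\R^p$, we associate a vector field $X_K$ on $M$ in one of three ways.
\begin{enumerate}[label={[P\arabic*]}]
\item \emph{General:} $K$ is a vector field on $\R^D$ and $X_K$ is its orthogonal projection to $TM$.
\item \emph{Volume preserving:} $M$ has a real-analytic volume form $\varpi$, $K$ is an $(n-2)$-form, and $\iota_{X_K}\varpi=\mathrm dK|_M$.
\item \emph{Hamiltonian:} $M$ has a real-analytic symplectic form $\varpi$, $K$ is scalar, and $\iota_{X_K}\varpi=\mathrm dK|_M$.
\end{enumerate}
Let $\mathcal A_\sigma$ be the Banach space of those $K$ which are bounded and holomorphic on the $\sigma$-neighbourhood of $M$ in $\mathbb C^D$ and real at real points, with the supremum norm. We write $\Phi_K$ for the time-one map of $X_K$ and put
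\[
f_K=f\circ\Phi_K .
\]
If $f$ is real-analytic and $K\to0$ in $\mathcal A_\sigma$, then $f_K\to f$ uniformly on a fixed complex neighbourhood of $M$. This is convergence in the usual (inductive limit) real-analytic topology.

\subsection{Main results}

\begin{thmx}\label{thm:A}
The accessible partially hyperbolic diffeomorphisms form an open subset of $\mathrm{Diff}^1(M)$.
\end{thmx}

The dynamics plays almost no role in the proof. We deduce Theorem \ref{thm:A} from the following statement, which for smooth flows goes back to Sussmann \cite{Sus}.

\begin{thmAp}
Suppose that finitely many continuous flows on $M$ generate a group which acts transitively. Then the same is true of any continuous flows that are sufficiently close to them, uniformly on $[-1,1]\times M$.
\end{thmAp}

\begin{thmx}\label{thm:B}
Let $f$ be a $C^2$ partially hyperbolic diffeomorphism of a real-analytic manifold $M$, and fix one of the classes \textup{[P1]--[P3]}. There is $\sigma_0>0$ such that, for each $0<\sigma\le\sigma_0$, the map $f_K$ is accessible for all $K$ in an open and dense subset of some ball $\mathcal B\subset\mathcal A_\sigma$ centered at $0$.
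\end{thmx}

Together, Theorems \ref{thm:A} and \ref{thm:B} prove the accessibility conjecture of Pugh and Shub in the real-analytic category, for general, volume preserving and symplectic maps.

\begin{thmx}\label{thm:C}
Let $f$ be a real-analytic partially hyperbolic diffeomorphism preserving a real-analytic volume form or symplectic form $\varpi$. Then $f$ is a limit, in the real-analytic topology, of $\varpi$-preserving diffeomorphisms $g$ with the following property. Every $\varpi$-preserving $C^2$ diffeomorphism which is $C^1$-close to $g$ is topologically mixing, and it is ergodic if $f$ is center bunched.
\end{thmx}

\subsubsection*{Comparison with the blender approach}
Theorem \ref{thm:C} needs no product structure, elliptic point or pinching, and its last assertion answers the two questions from \cite{Par} for center bunched maps. It does not contain the results of \cite{Par}. Those hold for all small parameters along a typical direction, and they also cover invariant laminations of maps which are not globally partially hyperbolic.

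\subsubsection*{Main ideas and their origins}
The stability of accessibility is traditionally obtained from a family of paths whose endpoint map has non-zero degree \cite{GPS,PS}. We show that such a family always exists. The local homology groups of the space of paths form sheaves over $M$, and the point is to prove that these sheaves are locally constant, although their stalks need not be finitely generated (compare Bredon \cite{Bre69}). For this we adapt the principle of Gleason and Palais \cite{GP} that finite dimension forces local compactness for arcwise connected groups.

For Theorem \ref{thm:B}, the obstacle is that $su$-paths depend only H\"older continuously on the map, so even the tails of an analytic perturbation may outweigh its intended effect. We use paths whose orbits meet only extremely small tails, and we estimate their endpoints by volume, which is distorted boundedly, rather than by distance. The second moment estimates are in the tradition of projection and intersection theorems \cite{Mat} and of Tsujii's transversality method \cite{Tsu}. The use of many independent attempts to handle all starting points at once is taken from \cite{LZ}.

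\subsection{Some open problems}

\subsubsection*{The width of analyticity}
Our $\sigma_0$ is small and depends on $f$. We do not know whether Theorem \ref{thm:B} holds for every $\sigma$.

\subsubsection*{Accessibility classes}
Proposition \ref{prop:lc} gives local compactness of accessibility classes in their intrinsic topology. We do not know whether they are always topological manifolds.

\subsubsection*{Ergodicity}
If accessibility implies ergodicity, as conjectured in \cite{PS}, then center bunching can be removed from Theorem \ref{thm:C}. We do not address that conjecture.

\section{Definitions, strategy and proof of Theorems \ref{thm:A} and \ref{thm:B}}

In this section we reduce the main theorems to four statements, which are proved in Sections \ref{sec:lc}--\ref{sec:random}. All homology and cohomology groups have coefficients in $\mathbb Z/2$.

\subsection{Groups generated by flows}
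Let $G$ be the free product of $m$ copies of $\R$. A \emph{$G$-space} is a topological space with $m$ continuous flows, and $G$ acts on it in the obvious way. Each word $w\in\{1,\dots,m\}^k$ defines a multiplication map $\gamma_w:\R^k\to G$. Let $G_k$ be the union of the sets $\gamma_w([-k,k]^k)$ over the words of length $k$.

We give $G$ the quotient topology defined by all the $\gamma_w$. If $Y$ is locally compact and Hausdorff, a map defined on $G\times Y$ is continuous as soon as its compositions with the maps $\gamma_w\times\mathrm{id}$ are. An \emph{arc} in $G$ is a map $\gamma(s)=\gamma_w(t(s))$ with $t:[0,1]\to\R^k$ continuous. Products and inverses of arcs are arcs, and left multiplication by an arc is a homotopy of maps $G\to G$.

\begin{defn}
An \emph{admissible path} in a $G$-space $Y$ is a path $s\mapsto\gamma(s)y$, where $\gamma$ is an arc. We may always assume $\gamma(0)=1$. If $V\subset Y$ is open, the \emph{$V$-class} of $y\in V$ is the set of endpoints of admissible paths that start at $y$ and stay in $V$.
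\end{defn}

Admissible paths can be reversed and concatenated, so the $V$-classes partition $V$.

\begin{lem}\label{lem:flows}
Let $f$ be partially hyperbolic. For $h$ in a $C^1$-neighbourhood of $f$ there are continuous flows $\phi^1_h,\dots,\phi^m_h$, depending continuously on $h$, such that the orbits of $G$ are the accessibility classes of $h$. For some $k$, the endpoints of every leg of length less than $1$ are related by an element of $G_k$.
\end{lem}

\begin{proof}
Take a smooth chart $(u,v)\in(-3,3)^n$ in which $E^s$ is almost parallel to the $u$-coordinates. Over $(-2,2)^n$, write the stable plaque of $h$ through $(0,v)$ as a graph $u\mapsto\Gamma_h(u,v)$. Then $(u,v)\mapsto(u,\Gamma_h(u,v))$ is a foliation chart, and both it and its inverse depend continuously on $h$. Let $b\ge0$ be smooth, compactly supported in $(-2,2)^n$ and equal to $1$ on $[-1,1]^n$. Transport the flows of the fields $b\,\partial_{u_i}$ by the foliation chart and extend them by the identity. They preserve each stable leaf. Two points of a plaque in the image of $[-1,1]^n$ are joined by using each flow once, for time at most $2$. Do this for both foliations, in finitely many charts whose central cubes $(-\frac12,\frac12)^n$ cover $M$.
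\end{proof}

The following is the common source of Theorems \ref{thm:A} and \ref{thm:B}.

\begin{prop}[Local compactness]\label{prop:lc}
Let $Y$ be a Hausdorff $G$-space and $\xi\in Y$. Suppose that the compact sets $G_k\xi$ have bounded covering dimension. Then there are $k$, an open set $W\subset Y$ and a non-empty set $S\subset W\cap G_k\xi$ which is closed in $W$ and is a union of $W$-classes.
\end{prop}

\begin{cor}[Exterior ball]\label{cor:ball}
Suppose that $M$ is a $G$-space and the action is not transitive. Then there are an open Riemannian ball $B$ and a point $x\in\partial B$ such that, for every $k$, the set $G_kx\cap B$ does not accumulate at $x$.
\end{cor}

\begin{thm}[Essential families of paths]\label{thm:ess}
Suppose that $M$ is a $G$-space and the action is transitive. Fix $x\in M$ and let $\ev(\gamma)=\gamma x$. Then for some $y\in M$ the homomorphism
\[
\ev_*:H_n(G,G\setminus\ev^{-1}(y))\longrightarrow H_n(M,M\setminus\{y\})
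\]
is non-zero.
\end{thm}

\subsection{Reachability at a single scale}
Put
\begin{equation}\label{eq:L}
L=2n^2(n+2),\qquad \ell=2L+3 .
\end{equation}
Let $\mathcal R_h(x)$ be the set of endpoints of $su$-paths of $h$ that start at $x$ and have at most $2\ell+1$ legs, each of length less than $1$. Distances refer to the metric fixed in Section \ref{sec:facts}.

\begin{prop}\label{prop:reach}
Let $f$ be as in Theorem \ref{thm:B}. There are $\alpha,r_0,\sigma_0>0$ and, for each $0<\sigma\le\sigma_0$, an open ball $\mathcal B\subset\mathcal A_\sigma$ centered at $0$, with the following property. For every $K_0\in\mathcal B$ and $x_*\in M$ there is a sequence $K_N\to K_0$ in $\mathcal A_\sigma$ such that, for large $N$,
\[
x,x'\in B(x_*,r_0),\quad d(x,x')\le e^{-\alpha N}\quad\Longrightarrow\quad d\big(x',\mathcal R_{f_{K_N}}(x)\big)\le e^{-2\alpha N}.
\]
\end{prop}

\subsection{Proof of Theorems \ref{thm:A} and A$'$}
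By Lemma \ref{lem:flows} it suffices to prove Theorem A$'$. Consider a sequence of actions converging to a transitive one, with evaluation maps $\ev_j$ at $x$. Theorem \ref{thm:ess} gives a singular chain $z$ in $G$ and a small closed ball $\Delta$ around $y$ such that $\ev(\partial z)$ avoids $\Delta$ and $\ev_*z$ generates $H_n(M,M\setminus\Delta)$.

The map $(j,\gamma)\mapsto\ev_j(\gamma)$, with $\ev_\infty=\ev$, is continuous on $(\mathbb N\cup\{\infty\})\times G$. Hence $\ev_j\to\ev$ uniformly on the support of $z$. For large $j$, the homotopy along short geodesics shows that $\ev_{j*}z$ also generates $H_n(M,M\setminus\Delta)$. Its support therefore contains $\Delta$, so $\Delta$ lies in one orbit of the $j$-th action. Finally, finitely many translates $\gamma^{-1}(\operatorname{int}\Delta)$ cover $M$ for the limit action, and the same elements $\gamma$ work for the $j$-th action when $j$ is large. That action is therefore transitive. \qed

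\subsection{Proof of Theorem \ref{thm:B}}
Openness follows from Theorem \ref{thm:A}. Let $x_*$ range over a finite $r_0/2$-dense subset of $M$. For $j\ge1$, let $\mathcal F_{j,x_*}$ be the set of $K\in\mathcal B$ for which there are $x,y\in M$ with
\[
d(x,x_*)\le r_0/2,\qquad d(x,y)=1/j,\qquad \mathcal R_{f_K}(x)\cap B(y,1/j)=\emptyset .
\]
This set is closed in $\mathcal B$, because an $su$-path with legs shorter than $1$ can be continued to nearby maps and starting points.

If $f_K$ is not accessible, apply Corollary \ref{cor:ball} to the action of Lemma \ref{lem:flows}. We have $\mathcal R_{f_K}(x)\subset G_kx$ for some $k$. Replacing $B$ by a small ball inside it which still has $x$ on its boundary, we see that $K$ lies in some $\mathcal F_{j,x_*}$.

On the other hand, no $K_0$ is interior to $\mathcal F_{j,x_*}$. Otherwise $K_N\in\mathcal F_{j,x_*}$ for large $N$, with $K_N$ as in Proposition \ref{prop:reach}. Take corresponding points $x,y$, and let $x'$ be at distance $e^{-\alpha N}$ from $x$ on a minimizing geodesic to $y$. Then $B(x',e^{-\alpha N})\subset B(y,1/j)$ misses $\mathcal R_{f_{K_N}}(x)$, contradicting the proposition. Baire's theorem concludes the proof. \qed

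\section{Local compactness of orbits}\label{sec:lc}

\begin{proof}[Proof of Proposition \ref{prop:lc}]
Each $G_k\xi$ is a continuous Hausdorff image of a compact metric space, hence is metrizable. Consider the groups
\[
H^i_c(X\cap U)=\check H^i(X,X\setminus U),
\]
where $X$ is a compact subset of some $G_k\xi$ and $U\subset Y$ is open (see \cite{Bre} for their standard properties). They all vanish when $i$ exceeds the dimension bound. Let $i$ be the largest degree in which one of them, say $H_c^i(X\cap W)$, is non-zero, and choose a non-zero linear functional $\varphi$ on this group.

Call an open set $U\subset W$ \emph{null} if $\varphi$ vanishes on the image of $H^i_c(X\cap U)\to H^i_c(X\cap W)$. By the Mayer--Vietoris sequence and the maximality of $i$, the map
\[
H^i_c(X\cap U_1)\oplus H^i_c(X\cap U_2)\longrightarrow H^i_c(X\cap(U_1\cup U_2))
\]
is onto. So finite unions of null sets are null. Since supports are compact, arbitrary unions are null too. The complement $S$ in $W$ of the largest null set is therefore non-empty and closed in $W$. It lies in $X$, because $W\setminus X$ is null.

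Let $\gamma(s)\zeta$ be an admissible path in $W$ with $\gamma(0)=1$ and $\zeta\in S$. Put $\eta_s=\gamma(1)\gamma(s)^{-1}$. Every small enough open neighbourhood $U$ of $\gamma(1)\zeta$ satisfies $\eta_s^{-1}U\subset W$ for all $s$. The set $X'=\bigcup_s\eta_sX$ is a compact subset of some $G_{k'}\xi$, and
\[
\eta_s:(X,X\setminus W)\longrightarrow(X',X'\setminus U)
\]
is a homotopy of maps of pairs. So $\eta_s^*$ does not depend on $s$. It factors as
\[
H^i_c(X'\cap U)\longrightarrow H^i_c(\eta_sX\cap U)\cong H^i_c(X\cap\eta_s^{-1}U)\longrightarrow H^i_c(X\cap W).
\]
The first arrow is onto, since the next term of its exact sequence is $H^{i+1}_c(X'\cap(U\setminus\eta_sX))=0$. Hence the image of the last arrow does not depend on $s$. The set $\eta_0^{-1}U$ contains $\zeta$, so it is not null. Thus $\eta_1^{-1}U=U$ is not null either. As $U$ is arbitrarily small, $\gamma(1)\zeta\in S$.
\end{proof}

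\begin{proof}[Proof of Corollary \ref{cor:ball}]
Since $M$ is connected, some orbit $G\xi$ is not open, and then it has empty interior. Take $W$ and $S\subset G\xi$ from Proposition \ref{prop:lc}. Choose $y\notin S$ very close to a point of $S$. It has a nearest point $x\in S$, and the ball $B=B(y,d(x,y))$ misses $S$.

Suppose that $G_kx\cap B$ accumulates at $x$. Passing to a subsequence, we find a word $w$ and $t_j\to t$ with $\gamma_w(t_j)x\in B$ and $\gamma_w(t)x=x$. For large $j$, the segment from $t$ to $t_j$ defines an admissible path in $W$. Hence $\gamma_w(t_j)x\in S$, a contradiction.
\end{proof}

\section{Existence of essential families of paths}

In this section $G$ acts transitively on $M$, and we prove Theorem \ref{thm:ess}.

\subsection{Equivariant sheaves are locally constant}
We start with an elementary case of Effros' theorem \cite{Eff}.

\begin{lem}\label{lem:effros}
Every connected open set $V\subset M$ is a single $V$-class.
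\end{lem}

\begin{proof}
Let $y\in V$. By Baire's theorem there are a word $w$ and a parameter $t_0$ such that $\gamma_w(O)y$ has interior for every closed ball $O$ centered at $t_0$. Take $O$ so small that $\gamma_w(t')^{-1}\gamma_w(t)y\in V$ for all $t,t'\in O$. Choose $t'\in O$ with $\gamma_w(t')y$ interior to $\gamma_w(O)y$. Then $\gamma_w(t')^{-1}\gamma_w(O)y$ is a neighbourhood of $y$ contained in its $V$-class. So all $V$-classes are open.
\end{proof}

\begin{prop}\label{prop:cover}
Let $\cE$ be a non-empty $G$-space, not assumed Hausdorff. Every equivariant local homeomorphism $\pi:\cE\to M$ is a covering map.
\end{prop}

\begin{proof}
Let $a$ be a continuous section over a connected open set $V$, and let $\gamma(s)y$ be an admissible path in $V$ with $\gamma(0)=1$. The path $\gamma(s)^{-1}a(\gamma(s)y)$ lies in a discrete fiber, so
\begin{equation}\label{eq:sec}
a(\gamma(s)y)=\gamma(s)a(y).
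\end{equation}
By Lemma \ref{lem:effros}, two sections over $V$ which agree at one point agree everywhere. Hence $\cE$ is Hausdorff. By \eqref{eq:sec} and Lemma \ref{lem:effros} again, for any connected open $V$ the $\pi^{-1}V$-classes are open. They are therefore the connected components of $\pi^{-1}V$, and each of them projects onto $V$.

Let $I$ be a fiber of $\pi$, and let $Y\subset\cE^I$ consist of the families whose entries all lie over one point of $M$. This is a Hausdorff $G$-space. Let $\xi\in Y$ be the tautological family, $\xi_i=i$. The projection $G_k\xi\to M$ has totally disconnected fibers, so $\dim G_k\xi\le n$ by Hurewicz's theorem \cite[Theorem VI.7]{HW}. Take $k,W,S$ from Proposition \ref{prop:lc}, and choose $\zeta\in S$, lying over $y\in M$. Its entries $\zeta_i$ enumerate $\pi^{-1}(y)$.

By the definition of the product topology, there are an open ball $V\ni y$, a finite set $I_0\subset I$ and sections $a_i$ over $V$ through $\zeta_i$, for $i\in I_0$, such that $W$ contains every family over $V$ whose $i$-th entry lies in $a_i(V)$ for all $i\in I_0$. By \eqref{eq:sec}, an admissible path which starts at $\zeta$ and stays over $V$ remains in $W$. So it remains in $S\subset G_k\xi$.

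It follows that, for \emph{every} $i\in I$, the component of $\pi^{-1}V$ through $\zeta_i$ lies in the compact set $G_k\xi_i$. Its projection to $V$ is then a proper local homeomorphism, hence a covering, hence a homeomorphism. So $V$ is evenly covered, and the translates of $V$ cover $M$.
\end{proof}

\subsection{Local homology of the space of paths}
For compact $A\subset M$ put
\[
\cH_i(A)=H_i(G,G\setminus\ev^{-1}A),
\]
using singular homology. There are restriction maps to smaller compact sets. If $A_j$ decreases to $A$, then $\cH_i(A)=\varinjlim\cH_i(A_j)$, because singular chains have compact support. There is also the Mayer--Vietoris sequence
\[
\cdots\to\cH_{i+1}(A\cap A')\xrightarrow{\ \partial\ }\cH_i(A\cup A')\to\cH_i(A)\oplus\cH_i(A')\to\cH_i(A\cap A')\to\cdots
\]
Write $a_y$ for the restriction of $a\in\cH_i(A)$ to $y\in A$. Give $\cE_i=\bigsqcup_y\cH_i(\{y\})$ the topology with basis $\{a_y:y\in U\}$, where $a\in\cH_i(A)$ and $U\subset A$ is open in $M$. Then $\cE_i\to M$ is a local homeomorphism. Left multiplication makes $G$ act on $\cE_i$ by homeomorphisms.

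\begin{lem}\label{lem:locconst}
Each $\cE_i\to M$ is a covering map.
\end{lem}

\begin{proof}
By Proposition \ref{prop:cover} it suffices to check that each generating flow $\phi_t$ is continuous on $\cE_i$, and it is enough to do so at $t=0$. Let $a\in\cH_i(A)$, and suppose $\phi_sy\in A$ for all $s$ between $0$ and $t$. Left multiplication by $\phi_{t-s}$ is a homotopy of maps
\[
(G,G\setminus\ev^{-1}A)\longrightarrow(G,G\setminus\ev^{-1}(\phi_ty)).
\]
Comparing $s=0$ with $s=t$ gives $\phi_ta_y=a_{\phi_ty}$, which is the required continuity.
\end{proof}

\begin{lem}\label{lem:cube}
If $Q\subset M$ is an embedded cube of any dimension and $y\in Q$, then $\cH_i(Q)\to\cH_i(\{y\})$ is an isomorphism for all $i$.
\end{lem}

\begin{proof}
Trivialize $\cE_i$ over $Q$, with fiber $F_i=\cH_i(\{y\})$. Let $A\subset Q$ be a product of closed intervals, possibly degenerate. A class in $\cH_i(A)$ extends to a neighbourhood of $A$, so it defines a continuous, hence constant, section over $A$. This gives linear maps $\cH_i(A)\to F_i$ compatible with restrictions. We show that they are bijective by induction on $\dim A$. The case of a point is clear.

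Write $A=I\times A'$ with $I$ non-degenerate. By induction and the direct limit property, a given $v\in F_i$ is attained on $I'\times A'$ for every short interval $I'\subset I$. For adjacent intervals, the chosen classes agree on the common slice $\{s\}\times A'$, again by induction. The Mayer--Vietoris sequence glues them. This proves surjectivity, in every degree and for every subinterval of $I$.

Consequently the connecting maps $\partial$ vanish for adjacent intervals. A class with image $0\in F_i$ vanishes on every slice, hence over every short interval, hence on $A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ess}}
The maps $\ev_*:\cH_i(A)\to H_i(M,M\setminus A)$ commute with restrictions and connecting maps. Suppose that the theorem fails. Then $\ev_*=0$ in every degree when $A$ is a point. Work in a coordinate chart. If $A$ is a round disc or a hemisphere and $y\in A$, the map $H_i(M,M\setminus A)\to H_i(M,M\setminus\{y\})$ is injective, so $\ev_*=0$ for these sets as well.

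We claim that $\ev_*=0$ on round spheres $\Sigma^j=\partial\Delta^{j+1}$ for $0\le j<n$. This is clear for $j=0$. Let $j\ge1$, let $a\in\cH_i(\Sigma^j)$, and take $y$ on the equator $\Sigma^{j-1}$. By Lemma \ref{lem:cube}, after subtracting the restriction of a class on $\Delta^{j+1}$ we may assume $a_y=0$. By the same lemma, $a$ then vanishes on both hemispheres. So $a=\partial a'$ with $a'\in\cH_{i+1}(\Sigma^{j-1})$, and the claim follows by induction.

Now let $\Delta=\Delta^n$. The triple $(G,\,G\setminus\ev^{-1}\partial\Delta,\,G\setminus\ev^{-1}\Delta)$ gives an exact sequence
\[
\cH_1(\partial\Delta)\longrightarrow H_0(\ev^{-1}\operatorname{int}\Delta)\longrightarrow\cH_0(\Delta)\longrightarrow\cH_0(\partial\Delta).
\]
The last arrow is injective by Lemma \ref{lem:cube}, so the first is onto. By the claim and naturality, $\ev_*:H_0(\ev^{-1}\operatorname{int}\Delta)\to H_0(\operatorname{int}\Delta)$ is zero. This is absurd, because $\ev$ is surjective. \qed

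\section{Paths which avoid the perturbation}\label{sec:paths}

From now on $f$ is $C^2$. We construct many $su$-paths with vertices in prescribed small balls, such that the orbits which determine their legs stay away from those balls. Every statement about one foliation has a counterpart for the other, obtained by inverting the map.

\subsection{Standing facts}\label{sec:facts}
Fix a smooth adapted metric for which the three bundles are almost orthogonal. Write $W^*_h(x,b)$ for the ball of radius $b$ in a leaf, $m^*$ for leaf volume and $m$ for volume on $M$. By the classical theory \cite{BP,HPS} there are $\frac14<\lambda<1$, $\Lambda>4$, $C>0$, a small $R<\frac1{100}$ and a small $C^2$-neighbourhood $\cU$ of $f$ such that every $h\in\cU$ has the following properties.
\begin{enumerate}[label={[F\arabic*]}]
\item\label{F1} \emph{Contraction and distortion.} The maps $h^{\pm1}$ are $\Lambda$-Lipschitz, and $h^{-1}$ contracts unstable leaves by the factor $\lambda$. The discs $W^u_h(x,100R)$ are uniformly $C^1$, and on them the leaf distance is at most $\lambda^{-1/2}d$. On each such disc, the leafwise Jacobian of $h^{-k}$, $k\ge0$, is constant up to the factor $C$.
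\item\label{F2} \emph{Absolute continuity.} For $*=s,u$ and Borel $F\ge0$,
\[
\int_M\int_{W^*_h(z,5R)}F(z,w)\,dm^*(w)\,dm(z)\le C\int_M\int_{W^*_h(w,5R)}F(z,w)\,dm^*(z)\,dm(w).
\]
\end{enumerate}
We also need the following standard cone estimate. It is proved in Appendix \ref{sec:app}, for a suitable choice of the same constants.

\begin{lem}\label{lem:det}
Let $h,\tilde h\in\cU$ and $w\in W^s_h(v,b)$ with $b\le20R$. Let $\tilde v,\tilde w$ be within $R$ of $v,w$. If
\[
d(\tilde h^k\tilde v,h^kv)\le\Lambda^{-N}\quad\text{and}\quad d(\tilde h^k\tilde w,h^kw)\le\Lambda^{-N}\qquad\text{for }1\le k\le N,
\]
then $\tilde w$ is within $C\lambda^N$ of $W^s_{\tilde h}(\tilde v,2b+6R)$.
\end{lem}

Take $\tilde w=w$ and $\delta=d(v,\tilde v)+d_{C^0}(h,\tilde h)$, and let $N$ be maximal with $\Lambda^{2N+2}\delta\le1$. We obtain $\theta\in(0,1)$ such that $w$ is within $C\delta^\theta$ of $W^s_{\tilde h}(\tilde v,2b+6R)$.

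Call a pair of points a \emph{$\delta$-leg} of $h$ if they are within $\delta$ of the two ends of a leg of length less than $20R$. By induction,
\begin{equation}\label{eq:chain}
\text{a chain of $2\ell+1$ $\delta$-legs from $x$ to $x'$ gives}\quad d(x',\mathcal R_h(x))\le C\delta^{\theta^{2\ell+1}} .
\end{equation}

\subsubsection*{Moves}
Given $x_*\in M$, use exponential coordinates $(x^s,x^c,x^u)$ at $x_*$, adapted to the splitting of $f$. We take $R$ and $\cU$ so small that, within $100R$ of $x_*$, stable and unstable plaques are graphs of slope less than $1/(100\ell)$ over $x^s$ and $x^u$ respectively.

For odd $j$ and $|t|<R$, the \emph{$j$-th move} $\mv^j_h(v,t)$ is the point of the unstable plaque of $v$ with $x^u=t$. For even $j$ it is the point of the stable plaque with $x^s=t$. A sequence of at most $\ell$ moves starting close to $x_*$, even with very small jumps between them, keeps each of the three coordinates below $2R$ and has legs shorter than $5R$. We have
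\begin{equation}\label{eq:holder}
d\big(\mv^j_h(v,t),\mv^j_{\tilde h}(\tilde v,t)\big)\le C\big(d(v,\tilde v)+d_{C^0}(h,\tilde h)\big)^\theta .
\end{equation}
Put $\varsigma_j=(-1)^{j+1}$, so that $h^{\varsigma_j}$ expands the $j$-th leg. If $v$ is the endpoint of a $j$-th move, we call $h^{\varsigma_jk}v$, $k\ge1$, its \emph{free iterates}.

\subsection{Survival estimates}
In this subsection $h\in\cU$, and $C$ depends only on $f$. For $k\ge0$ and $s\le R$ put
\[
D_k(z,s)=h^{-k}W^u_h(h^kz,s).
\]
By \ref{F1}, the volume of this set is comparable to $s^{\dim E^u}$ divided by the unstable Jacobian of $h^k$ at any of its points.

\begin{lem}\label{lem:hit}
Let $z$ be uniformly distributed on $W^u_h(y,s)$, with $s\le5R$, and let $\tau>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $k\ge0$ and $y'\in M$ we have $\Pb(d(h^kz,y')\le\tau)\le C\tau(1+\lambda^k/s)$.
\item If $s=5R$ and $k\neq0$, then $\Pb(d(h^kz,z)\le\tau)\le C\tau$.
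\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $A$ be the event and $s'=\min(R,\lambda^{-k}s)$. We may assume that $\tau$ is much smaller than $s'$. Choose a maximal $Z\subset A$ whose image under $h^k$ is $s'$-separated in the leaf. The sets $D_k(z,s'/2)$, $z\in Z$, are disjoint and lie in $W^u_h(y,2s)$. Two points of $h^kA$ at leaf distance at most $R$ are at leaf distance less than $C\tau$. So the sets $D_k(z,C\tau)$, $z\in Z$, cover $A$, and $\Pb(A)\le C\tau/s'$.

(b) Let $k>0$, and let $z,z'$ be points of the event whose $k$-th images are at leaf distance $b\le R$. Then $\lambda^{1/2}b\le\lambda b+2\tau$, so $b\le C\tau$, and the argument of (a) applies. For $k<0$ the same inequality holds for the leaf distance between $z$ and $z'$, and we argue at time $0$.
\end{proof}

\begin{lem}\label{lem:spread}
Let $\zeta$ be a random point of an unstable leaf with density at most $A$. Given $\zeta$, let $z$ be uniform on a subset of $D_k(\zeta,s)$ of relative volume at least $p$. Then $z$ has density at most $CA/p$.
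\end{lem}

\begin{proof}
The conditions $z\in D_k(\zeta,s)$ and $\zeta\in D_k(z,s)$ are equivalent, and they imply that the two sets have comparable volume. Integrate over $\zeta$.
\end{proof}

\begin{lem}\label{lem:surv}
Given $\kappa>0$ and $P\ge1$, the following holds for all small $s$. For any set $\cC\subset M$ of at most $P$ points, any $y$ and any $N$, the points $z\in W^u_h(y,s)$ with
\[
d(h^kz,\cC)>10s^2\qquad\text{for }0\le k<N
\]
have relative volume at least $C^{-1}e^{-\kappa N}$.
\end{lem}

\begin{proof}
Let $p_N$ be the infimum of this relative volume over $y$, so $p_0=1$. Put $J=\lceil2\log s/\log\lambda\rceil$. Call $\zeta\in W^u_h(y,s/2)$ good if $d(h^k\zeta,\cC)>10s^2+\lambda^{J-k}s$ for $0\le k<J$. By Lemma \ref{lem:hit}, the proportion of points that are not good is at most
\[
CP\sum_{k<J}(10s^2+\lambda^{J-k}s)(1+\lambda^k/s)\le CP(s+Js^2)\le\tfrac12 .
\]
If $\zeta$ is good, then $D_J(\zeta,s)$ lies in $W^u_h(y,s)$ and satisfies the avoidance condition before time $J$. A proportion at least $p_N/C$ of it satisfies the condition before time $J+N$. Lemma \ref{lem:spread} gives $p_{N+J}\ge p_N/C_1$, with $C_1$ depending only on $f$. So $p_N\ge C_1^{-1-N/J}$, and $J\to\infty$ as $s\to0$.
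\end{proof}

\subsection{A tree of reference paths}
If $O$ is a ball, $\frac12O$ and $\frac23O$ denote concentric balls.

\begin{prop}\label{prop:tree}
Fix $q\ge1$ and $\kappa>0$. For every small $r>0$, with $\rho=r^4$, there are radii $0<r_0<\dots<r_\ell<\rho/10$ and a constant $c_1>0$ with the following property. For all $g\in\cU$ and $x_*\in M$ there are vertices $\bar v^i_j$, $1\le i\le q$, $0\le j\le\ell$, with $\bar v^i_0=x_*$, with $\bar v^i_1$ independent of $i$, and with $\bar v^i_j=\mv^j_g(\bar v^i_{j-1},\bar t^{\,i}_j)$ for some $|\bar t^{\,i}_j|<R/2$. Put
\[
O^i_j=B(\bar v^i_j,r_j),\qquad \cC=\{\bar v^i_{2l+1}:1\le i\le q,\ 1\le l\le L+1\}.
\]
Then, for all $h\in\cU$ sufficiently $C^0$-close to $g$:
\begin{enumerate}[label={\textup{[T\arabic*]}}]
\item\label{T1} Each vertex in $\cC$ is more than $10r$ away from all the other vertices.
\item\label{T2} If $v\in O^i_j$ and $1\le|k|\le J_*:=\lceil\log\rho/\log\lambda\rceil$, then $d(h^kv,\cC)>r$.
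\item\label{T3} Let $v\in O^i_{j-1}$ and $N\ge0$. For a set of $t$ of Lebesgue measure at least $c_1e^{-\kappa N}$, the point $\mv^j_h(v,t)$ lies in $\frac12O^i_j$ and its first $N$ free iterates are more than $10r^2$ away from $\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose the vertices one after another, with independent uniform parameters. Put $J=\lfloor\log(1/r)/(2\log\Lambda)\rfloor$ and $\tau=10\sqrt r+\lambda^J$. For $|k|\le\log^2r$, consider the following events concerning a new vertex $v$ and an earlier vertex $u$:
\begin{enumerate}[label=(\roman*)]
\item $d(v,g^ku)\le\tau$;
\item $k\ne0$ and $d(g^kv,v)\le\tau$;
\item $g^kv$ is a free iterate and $d(g^kv,u)\le\tau$.
\end{enumerate}
By Lemma \ref{lem:hit}, each has probability at most $C\tau$. Since $\tau\log^2r\to0$, for small $r$ there is a choice for which none occurs. We claim that, for every vertex $v$ and every $c\in\cC$,
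\begin{equation}\label{eq:isol}
d(g^kv,c)>10r\qquad\text{if }|k|\le\log^2r\text{ and }(v,k)\ne(c,0).
\end{equation}
Suppose not. By (i) and (ii), $v$ was chosen after $c$. If $|k|\le J$, then $d(v,g^{-k}c)\le\tau$, which is (i). So $|k|>J$, and by (iii) $g^kv$ is not a free iterate. Hence $g^k$ contracts the leg joining $v$ to its parent $u$, and $d(g^ku,c)\le\tau$. This is (i), (ii) or (iii), according as $u$ precedes, equals or follows $c$. The claim is proved, and it contains \ref{T1}.

Put $r_j=r^{b_j}$, where $5\le b_\ell<\dots<b_0$ will depend only on $f$. All times used below are then $O(|\log r|)$, so \eqref{eq:isol} applies to them. Choose $b_\ell$ so that $\Lambda^{J_*}r_\ell\le r$. This gives \ref{T2}.

Given $b_j$, let $J_j=\lceil(b_j+1)\log r/\log\lambda\rceil$. By \eqref{eq:holder} we can choose $b_{j-1}$ so large that, for $v\in O^i_{j-1}$ and $h$ close to $g$, the point $z=\mv^j_h(v,\bar t^{\,i}_j)$ is within $\Lambda^{-J_j}r^{b_j+1}$ of $\bar v^i_j$. Say $j$ is odd. Then $D_{J_j}(z,r)\subset\frac12O^i_j$, and its first $J_j$ iterates are within $3r$ of the $g$-iterates of $\bar v^i_j$. So they are more than $7r$ away from $\cC$. Lemma \ref{lem:surv}, applied to $W^u_h(h^{J_j}z,r)$, gives \ref{T3}.
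\end{proof}

\subsection{Coupling}
Fix such a tree, with $r$ so small that Lemma \ref{lem:surv} also applies to $s=r^2$. From now on, multiplicative constants may depend on all the fixed data, but not on the large parameter $N$.

\begin{lem}\label{lem:couple}
There is $\beta\in(0,\theta)$, depending only on $f$, with the following property. Fix $\alpha'\in(0,1)$. Let $N$ be large, let $h$ be as in Proposition \ref{prop:tree}, and let $v,v'\in O^i_{j-1}$ satisfy $d(v,v')\le e^{-\alpha'N}$. Then there is a random pair $(t,t')$, each of whose components has density at most $Ce^{2\kappa N}$, such that $z=\mv^j_h(v,t)$ and $z'=\mv^j_h(v',t')$ satisfy:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $z,z'\in\frac23O^i_j$ and $d(z,z')\le e^{-\beta\alpha'N}$;
\item their first $N$ free iterates are more than $10\rho$ away from $\cC$.
\end{enumerate}
\end{lem}

\begin{proof}
Say $j$ is odd. Choose $t_0$ uniformly among the parameters satisfying the conditions of \ref{T3} for $v$. Let $\zeta,\zeta'$ be the moves from $v,v'$ with this parameter. Both have density at most $Ce^{\kappa N}$, and $d(\zeta,\zeta')\le Ce^{-\theta\alpha'N}$. Put $J=\lfloor\theta\alpha'N/(2\log\Lambda)\rfloor$. The first $J$ iterates of $D_J(\zeta,r^2)$ and of $D_J(\zeta',r^2)$ are more than $8r^2$ away from $\cC$. By Lemma \ref{lem:surv} with $s=r^2$, the points of either set that satisfy (b) have relative volume at least $C^{-1}e^{-\kappa N}$. Choose $z$ and $z'$ uniformly among them. Lemma \ref{lem:spread} bounds the densities, and $d(z,z')\le2\lambda^J+Ce^{-\theta\alpha'N}$.
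\end{proof}

The law of $(t,t')$ is given by an explicit rule, which depends measurably on $h,v,v'$.

\section{Random real-analytic perturbations}\label{sec:random}

In this section we prove Proposition \ref{prop:reach}. Each branch of the tree is one attempt to join two nearby points. The perturbations at its first $L$ centers spread the endpoints of the paths over sets of almost full dimension. The perturbation at its last center places an endpoint of each set almost on a common stable leaf.

\subsection{Order of the constants}
Let $\eta=n^2/L=1/(2n+4)$. We choose positive constants $\alpha_1,\alpha_2,\alpha,\alpha_0,\kappa$ and an integer $q$, in this order and depending only on $f$, such that
\begin{gather*}
2^{-\alpha_1}>\lambda^{\theta^\ell},\qquad \Lambda^{3\alpha_2}<2^{\alpha_1},\qquad e^{-2\alpha}>\lambda^{\alpha_2\theta^{2\ell+1}},\qquad \alpha_0<\min(\alpha_1,\beta^{\ell+1}\alpha),\\
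e^{(2\ell+2n+2)\kappa}<2^{\eta\alpha_0/4},\qquad 2^{q\eta\alpha_0/4}>\Lambda^{6n}.
\end{gather*}
We then fix $r,\rho,r_0$ as in Section \ref{sec:paths}. The width $\sigma_0$ and the ball $\mathcal B$ are chosen next, and $N\to\infty$ last. Put
\[
\varepsilon=e^{-\kappa N},\qquad \delta_0=2^{-\lfloor\alpha_0N\rfloor},\qquad\delta_1=2^{-\lfloor\alpha_1N\rfloor},\qquad N'=\lfloor\alpha_2N\rfloor .
\]

\subsection{The perturbation}
For $c\in M$ choose a real polynomial $Q_c$ on $\R^D$ with $Q_c\ge1$ on $B(c,\rho)$ and $Q_c\le-1$ on $M\setminus B(c,2\rho)$. By the Weierstrass theorem and compactness, finitely many polynomials suffice for all $c$. Define entire functions
\[
\chi_c=\Theta\big(\sqrt{4N\log\Lambda}\;Q_c\big),\qquad \Theta(u)=\frac1{\sqrt\pi}\int_{-\infty}^ue^{-s^2}ds .
\]
Up to an error $C\sqrt N\Lambda^{-4N}$ in the function and its first derivatives, $\chi_c$ equals $1$ on $B(c,\rho)$ and $0$ on $M\setminus B(c,2\rho)$. Moreover $|\Theta(u)|\le1+|\mathrm{Im}\,u|\,e^{(\mathrm{Im}\,u)^2}$, and $|\mathrm{Im}\,Q_c|\le C\sigma$ on the $\sigma$-neighbourhood of $M$. So we can fix $\sigma_0>0$ such that, for $\sigma\le\sigma_0$ and large $N$,
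\begin{equation}\label{eq:cut}
\|\chi_c\|_{\sigma}\le e^{\kappa N/2}.
\end{equation}

Let $\mathcal P$ be the space of polynomial maps $\R^D\to\R^p$ of degree at most $3$. A \emph{random polynomial} means $\varepsilon$ times a random element of $\mathcal P$ with a fixed smooth, compactly supported density. For $a\in\mathcal P$ and a given $K_0$ put
\[
T_a=\Phi_{K_0}^{-1}\circ\Phi_{K_0+a}.
\]
Take $\mathcal B$ so small that for $K_0\in\mathcal B$ we have $f_{K_0}\in\cU$ and $\|X_{K_0}\|_{C^0}<\rho/10$, and that the next lemma, proved in Appendix \ref{sec:app}, applies.

\begin{lem}\label{lem:two}
Let $K_0$ be small, $N$ large and $a$ a random polynomial. Let $z,z'$ be within $50R$ of $x_*$, with $d(z,z')\ge\tau$. In the coordinates at $x_*$, the point $T_az$ has density at most $C\varepsilon^{-n}$. The pair $(T_az,T_az')$ has a density bounded by $C\varepsilon^{-2n}\tau^{-n}$, with Lipschitz constant at most $C\varepsilon^{-2n-1}\tau^{-n-1}$. The same holds for $T_a^{-1}$.
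\end{lem}

Fix $K_0\in\mathcal B$ and $x_*$. Put $g=f_{K_0}$, and take the tree of Proposition \ref{prop:tree}. For a family $\ba=(a_c)_{c\in\cC}$ of elements of $\mathcal P$ of size $O(\varepsilon)$, put
\[
K_\ba=K_0+\sum_{c\in\cC}\chi_ca_c,\qquad g_\ba=f_{K_\ba}.
\]
By \eqref{eq:cut}, $\|K_\ba-K_0\|_\sigma\le Ce^{-\kappa N/2}$. In particular \ref{T2} and \ref{T3} apply to all $g_\ba$ when $N$ is large. Since $X_K$ depends linearly on the $1$-jet of $K$, Gronwall's inequality gives
\begin{equation}\label{eq:local}
\begin{aligned}
d(g_\ba y,\,gy)&\le\Lambda^{-3N}&&\text{if }d(y,\cC)\ge3\rho,\\
d(g_\ba y,\,gT_{a_c}y)&\le\Lambda^{-3N}&&\text{if }c\in\cC\text{ and }d(y,c)\le\rho/2 .
\end{aligned}
\end{equation}
We will use repeatedly that, for $h\in\cU$, a $C\Lambda^{-3N}$-pseudo-orbit of $h^{\pm1}$ of length $N$ stays within $\Lambda^{-N}$ of the orbit of its first point.

\subsection{Clean paths and the model walk}
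Fix a branch and omit its index. Let $a_1,\dots,a_{L+1}$ be the polynomials at its centers $\bar v_3,\bar v_5,\dots,\bar v_\ell$. Let $h$ be the map $g_\bb$ for which $\bb$ equals $a_1,\dots,a_L$ at the first $L$ of these centers and vanishes at all other points of $\cC$.

\begin{defn}
A \emph{clean path} is a sequence $v_j\in O_j$, $1\le j\le\ell$, with $v_j=\mv^j_h(v_{j-1},t_j)$ for $j\ge2$, such that for $j<\ell$ the first $N$ free $h$-iterates of $v_j$ are more than $8\rho$ away from $\cC$.
\end{defn}

For arbitrary parameters $t_2,\dots,t_\ell$ we define the \emph{model path} by $\hat v_1=v_1$ and
\[
\hat v_j=\begin{cases}\mv^j_g(T_{a_l}\hat v_{j-1},t_j)&\text{if }j=2l+2,\ 1\le l\le L,\\ \mv^j_g(\hat v_{j-1},t_j)&\text{otherwise.}\end{cases}
\]
It uses only the foliations of $g$. The perturbation enters through the jumps $T_{a_l}$.

\begin{lem}\label{lem:clean}
Let $(v_j)$ be a clean path, and let $(\hat v_j)$ be the model path with the same parameters.
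\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\ba$ equals $a_1,\dots,a_L$ at the first $L$ centers of the branch, then $v_j$ is within $C\lambda^N$ of $\mv^j_{g_\ba}(v_{j-1},t_j)$ for $2\le j\le\ell$.
\item For large $N$, $d(v_\ell,\hat v_\ell)\le\delta_1$.
\end{enumerate}
\end{lem}

\begin{proof}
The $j$-th leg is contracted by $h^{\varsigma_{j-1}}$. Under this map, the first $N$ iterates of both its ends are more than $7\rho$ away from $\cC$. For $v_{j-1}$ this is part of the definition. For $v_j$ it follows from \ref{T2} up to time $J_*$, after which the two orbits are within $\rho$ of each other. At time $0$, each vertex is either within $\rho/10$ of its own center or far from $\cC$.

By \eqref{eq:local}, these orbit segments are $C\Lambda^{-3N}$-pseudo-orbits of $g_\ba^{\varsigma_{j-1}}$, and Lemma \ref{lem:det} gives (a). They are also pseudo-orbits of $g^{\varsigma_{j-1}}$, once the initial point $v_{2l+1}$ of a stable leg is replaced by $T_{a_l}v_{2l+1}$. So $(v_j)$ satisfies the recursion of the model path with errors $C\lambda^N$. By \eqref{eq:holder}, $d(v_\ell,\hat v_\ell)\le C\lambda^{\theta^\ell N}\le\delta_1$.
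\end{proof}

\begin{lem}\label{lem:energy}
Let $a_1,\dots,a_L$ be independent random polynomials. Consider two model paths $(\hat v_j)$ and $(\hat v^*_j)$ from $v_1$, with the same $a_l$ and with independent uniform parameters. For $0<\delta<1$,
\[
\Pb\big(d(\hat v_\ell,\hat v^*_\ell)\le\delta\big)\le C\varepsilon^{-2n}\delta^{n-\eta}.
\]
\end{lem}

\begin{proof}
Put $\tau=\delta^{n/L}$. Each move has bounded density on a plaque. So the probability that $d(\hat v_{2l+1},\hat v^*_{2l+1})<\tau$ for all $1\le l\le L$ is at most $(C\tau)^L\le C\delta^n$.

Now fix $l$ and condition on the two paths up to index $2l+1$. Suppose their last points are at least $\tau$ apart. By Lemma \ref{lem:two}, after the jump $T_{a_l}$ the pair has density at most $C\varepsilon^{-2n}\tau^{-n}$ on $M\times M$. Condition also on $a_{l+1},\dots,a_L$. Each later jump has bounded Jacobian, and by \ref{F2} each later move multiplies the supremum of the density by at most $C$. So the conditional probability of ending within $\delta$ is at most $C\varepsilon^{-2n}\tau^{-n}\delta^n$. Sum over $l$.
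\end{proof}

Note that the H\"older exponent $\theta$ does not enter this estimate.

\subsection{Integration along a stable plaque}

\begin{lem}\label{lem:xray}
Let $\psi\in L^2$ be supported in $B(\bar v_\ell,\rho)$. Suppose that, in our coordinates, $\|\psi\|_1\le2$ and $|\int\psi u|\le C\delta\operatorname{Lip}(u)$ for all Lipschitz $u$, where $0<\delta<1$. Then for a random polynomial $a$ and every $y\in M$,
\[
\E\,\Big|\int_{W^s_g(y,\rho)}\psi\circ T_a^{-1}\,dm^s\Big|^2\le C\varepsilon^{-2n-1}\delta^{2\eta}\,(1+\|\psi\|_2^2).
\]
\end{lem}

\begin{proof}
The left side is the integral of $\E[\psi(T_a^{-1}w)\psi(T_a^{-1}w')]$ over pairs $w,w'$ in the plaque. The pairs with $d(w,w')<\tau$ have measure at most $C\tau$. For them the integrand is at most $C\varepsilon^{-n}\|\psi\|_2^2$, by Cauchy--Schwarz and Lemma \ref{lem:two}. For the other pairs, the Lipschitz bound on the joint density shows that it is at most $C\delta\varepsilon^{-2n-1}\tau^{-n-1}$. Take $\tau=\delta^{1/(n+2)}=\delta^{2\eta}$.
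\end{proof}

\subsection{Joining two nearby points}
Call $(v_1,v_1')\in O_1\times O_1$ a \emph{starting pair} if $d(v_1,v_1')\le e^{-\beta^2\alpha N}$ and the first $N$ forward $g$-iterates of both points are more than $9\rho$ away from $\cC$.

\begin{prop}\label{prop:attempt}
Let the $a_c$, $c\in\cC$, be independent random polynomials, and let $N$ be large. Fix a starting pair and a branch. There is an event of probability at least $1-2^{-\eta\alpha_0N/4}$, depending only on the polynomials of this branch, on which $v_1$ and $v_1'$ are joined by a chain of $2\ell-1$ pairs that are $C\lambda^{N'}$-legs of $g_\ba$.
\end{prop}

\begin{proof}
\textbf{Step 1: two close measures of large dimension.}
Fix $a_1,\dots,a_L$, and hence $h$. By \eqref{eq:local}, the first $N$ forward $h$-iterates of $v_1,v_1'$ are more than $8\rho$ away from $\cC$. Apply Lemma \ref{lem:couple} successively for $j=2,\dots,\ell-1$. Then choose $t_\ell=t'_\ell$ uniformly in
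\[
\Omega=\{t:\mv^\ell_h(v_{\ell-1},t)\in\tfrac23O_\ell\},
\]
which has measure at least $c_1$ by \ref{T3}. We obtain a random pair of clean paths with $d(v_\ell,v_\ell')\le e^{-\beta^{\ell+1}\alpha N}\le\delta_0$. The parameters of each path have joint density at most $Ce^{2\ell\kappa N}$.

Let $\mu,\mu'$ be the laws of $v_\ell,v'_\ell$. Let $\mu_\delta,\mu'_\delta$ be the densities obtained by convolving them, in our coordinates, with the uniform measure on the ball of radius $\delta$. Then $\|\mu_\delta\|_2^2\le C\delta^{-n}(\mu\times\mu)\{d\le C\delta\}$. Averaging over $a_1,\dots,a_L$ and using Lemmas \ref{lem:clean}(b) and \ref{lem:energy}, we get
\begin{equation}\label{eq:L2}
\E\|\mu_\delta\|_2^2+\E\|\mu'_\delta\|_2^2\le Ce^{(4\ell+2n)\kappa N}\delta^{-\eta}\qquad\text{for }\delta_1\le\delta\le\delta_0 .
\end{equation}

\textbf{Step 2: their integrals on stable plaques almost agree.}
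Let $a=a_{L+1}$, which is independent of $\mu$ and $\mu'$. Put
\[
F(y)=\int_{W^s_g(y,\rho)}\mu_{\delta_1}\circ T_a^{-1}\,dm^s,
\]
and define $F'$ in the same way from $\mu'$. The difference $\mu_{\delta_1}-\mu'_{\delta_1}$ is the sum of $\mu_{\delta_0}-\mu'_{\delta_0}$ and of the terms $\mu_{\delta/2}-\mu_\delta$ and $\mu'_\delta-\mu'_{\delta/2}$ for dyadic $\delta\in(\delta_1,\delta_0]$. Each term satisfies the hypotheses of Lemma \ref{lem:xray} at its own scale. For the first one this is because $d(v_\ell,v_\ell')\le\delta_0$. By \eqref{eq:L2} and summation of a geometric series,
\begin{equation}\label{eq:close}
\E\|F-F'\|_{L^1(m)}\le Ce^{(2\ell+2n+1)\kappa N}\delta_0^{\eta/2}.
\end{equation}

\textbf{Step 3: enough of these plaques avoid the perturbation.}
Let
\[
\mathcal G=\{y\in M:\ d(g^ky,\cC)>6\rho\ \text{ for }1\le k\le N'\}.
\]
We claim that there is $c_2>0$ such that, for all values of the polynomials,
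\begin{equation}\label{eq:lower}
\int_{\mathcal G}F\,dm\ge c_2e^{-\kappa N}.
\end{equation}
Let $h'$ be defined like $h$, but with the polynomial $a$ at the last center. Apply \ref{T3} to $h'$ and $v_{\ell-1}$. For a set of $t$ of measure at least $c_1e^{-\kappa N}$, the point $z=\mv^\ell_{h'}(v_{\ell-1},t)$ lies in $\frac12O_\ell$ and its first $N$ forward $h'$-iterates are more than $10r^2$ away from $\cC$. By \eqref{eq:local}, the first $N$ forward $g$-iterates of $T_az$ are then more than $9r^2$ away from $\cC$.

These $t$ lie in $\Omega$ by \eqref{eq:holder}, and for them $d(v_\ell,z)\le C\lambda^N\le\delta_1$ by Lemma \ref{lem:clean}(a). Since $\Lambda^{N'}\delta_1\to0$, every $w$ within $C\delta_1$ of $T_az$ satisfies $W^s_g(w,\rho)\subset\mathcal G$. The function $\mu_{\delta_1}\circ T_a^{-1}$ has integral at least $C^{-1}e^{-\kappa N}$ over the set of such $w$. Now \ref{F2} gives \eqref{eq:lower}.

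\textbf{Step 4: conclusion.}
By \eqref{eq:close}, Markov's inequality and the choice of $\kappa$, the event
\[
\|F-F'\|_{L^1(m)}<c_2e^{-\kappa N}
\]
has probability at least $1-2^{-\eta\alpha_0N/4}$. It depends only on $a_1,\dots,a_{L+1}$. On this event, \eqref{eq:lower} yields $y\in\mathcal G$ with $F(y)>0$ and $F'(y)>0$. So there are clean paths from $v_1$ and $v_1'$, with endpoints $z$ and $z'$, and points $w,w'\in W^s_g(y,\rho)$, such that
\[
d(T_az,w)\le C\delta_1,\qquad d(T_az',w')\le C\delta_1 .
\]
Whatever the polynomials on the other branches, all legs of these two paths are $C\lambda^N$-legs of $g_\ba$, by Lemma \ref{lem:clean}(a).

The first $N'$ forward $g$-iterates of $w,w'$ are more than $5\rho$ away from $\cC$. So \eqref{eq:local} gives
\[
d(g_\ba^kz,g^kw),\ d(g_\ba^kz',g^kw')\le C\Lambda^k\delta_1\le\Lambda^{-N'}\qquad\text{for }1\le k\le N'.
\]
By Lemma \ref{lem:det}, $(z,z')$ is a $C\lambda^{N'}$-leg of $g_\ba$. This completes the chain.
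\end{proof}

\subsection{Proof of Proposition \ref{prop:reach}}
Take a $\Lambda^{-3N}$-dense subset of $M$ with at most $C\Lambda^{3nN}$ points. The $q$ branches involve independent polynomials. So the probability that some starting pair in this net fails on all branches is at most
\[
C\Lambda^{6nN}\,2^{-q\eta\alpha_0N/4},
\]
which tends to $0$ by the choice of $q$. For large $N$, choose $\ba$ for which no such pair fails, and put $K_N=K_\ba$. Then $K_N\to K_0$ in $\mathcal A_\sigma$.

Let $x,x'\in O_0=B(x_*,r_0)$ with $d(x,x')\le e^{-\alpha N}$. Apply Lemma \ref{lem:couple} to the map $g_\ba$, with $j=1$. It gives points $z,z'\in\frac23O_1$ on the unstable plaques of $x,x'$, with $d(z,z')\le e^{-\beta\alpha N}$, whose first $N$ forward $g_\ba$-iterates are more than $10\rho$ away from $\cC$. By \eqref{eq:local}, nearest net points $v_1,v_1'$ form a starting pair. Proposition \ref{prop:attempt} then gives a chain of $2\ell+1$ pairs from $x$ to $x'$, all of them $C\lambda^{N'}$-legs of $g_\ba$. By \eqref{eq:chain},
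\[
d\big(x',\mathcal R_{g_\ba}(x)\big)\le C\lambda^{N'\theta^{2\ell+1}}\le e^{-2\alpha N}.\eqno\square
\]

\section{Proof of Theorem \ref{thm:C}}

By Theorem \ref{thm:B}, in the class [P2] or [P3], $f$ is a real-analytic limit of accessible $\varpi$-preserving maps $g=f_K$. By Theorem \ref{thm:A}, every $h$ which is $C^1$-close to $g$ is accessible. Suppose that $h$ is $C^2$ and preserves $\varpi$, and let $m$ now denote the invariant volume.

Center bunching is a $C^1$-open condition, and an accessible, center bunched, volume preserving $C^2$ diffeomorphism is ergodic \cite[Theorem 0.1]{BW}. This gives the last assertion.

Suppose that $h$ is not topologically mixing. Then $h^{k_j}(V)\cap U=\emptyset$ for some non-empty open sets $U,V$ and some $k_j\to\infty$. Let $\psi$ be a weak accumulation point of $\mathbf 1_U\circ h^{k_j}$ in $L^2(m)$. It is non-negative, has positive integral and vanishes almost everywhere on $V$. By a theorem of Coud\`ene \cite{Cou}, valid for invertible maps of metric spaces preserving a finite Borel measure, every such accumulation point is constant along stable sets and along unstable sets, after restriction to a set $M_0$ of full measure.

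Let $Y=\{\psi>0\}\cap M_0$, and let $Z$ be the support of $m|_Y$. Take $y\in Z$, a point $y'\in W^*_h(y,R)$ and a neighbourhood $V'$ of $y'$, where $R$ is the constant of Section \ref{sec:facts} for $h$. For all $z$ near $y$, the plaque $W^*_h(z,2R)$ meets $V'$ in positive leaf volume. For almost every $z\in Y$, almost all of this plaque lies in $M_0$ by \ref{F2}, and hence in $Y$. Applying \ref{F2} again gives $m(Y\cap V')>0$. So $y'\in Z$. Thus $Z$ is a non-empty union of accessibility classes which misses $V$, a contradiction. \qed

\appendix

\section{Two technical estimates}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:det}}
With $\lambda$ close to $1$, choose a continuous function $\nu:M\to(0,\lambda)$ such that
\[
\|Df|_{E^s}\|<\nu<\lambda\,\|(Df|_{E^c\oplus E^u})^{-1}\|^{-1},
\]
and take $\Lambda\ge2/\min\nu$. Put $\nu_k=\prod_{i<k}\nu(h^iv)$. If $R$ and $\cU$ are small, then within $200R$ of $h^kv$, in exponential coordinates, the derivatives of $h$ and $\tilde h$ are uniformly close to $Df(h^kv)$. So in this region they contract their own stable leaves by $\nu(h^kv)$. Also, if the difference $\xi$ of two points in this region satisfies $|\xi^s|\le|\xi^{cu}|$, then so does the difference of their $\tilde h$-images, and $|\xi^{cu}|$ is multiplied by at least $\nu(h^kv)/\lambda$.

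We may assume that $N$ is so large that $\Lambda^{-N}\le R\nu_N$. Let $w^*\in W^s_{\tilde h}(\tilde v,2b+6R)$ have the same stable coordinate as $\tilde w$ in the chart at $v$. By the hypothesis and induction, both $\tilde h^kw^*$ and $\tilde h^k\tilde w$ are within $50R\nu_k$ of $h^kv$ for $0\le k\le N$. Therefore
\[
\lambda^{-N}\nu_N\,d(w^*,\tilde w)\le C\,d(\tilde h^Nw^*,\tilde h^N\tilde w)\le C\nu_N ,
\]
which is the claim. \qed

\subsection{Proof of Lemma \ref{lem:two}}
In coordinates, consider the maps
\[
\Psi_{z,z'}:\mathcal P\to\R^{2n},\qquad a\mapsto\Big(T_az,\ \frac{T_az'-T_az}{|z'-z|}\Big).
\]
As $z'\to z$ along a unit direction $u$, they converge near $a=0$, with all derivatives in $a$, to $a\mapsto(T_az,DT_a(z)u)$. With these limits added they form a compact family, depending continuously on $K_0$ and on the chart.

For $K_0=0$, each member of the family is a submersion at $a=0$. For $z\ne z'$ this says that $a\mapsto(X_a(z),X_a(z'))$ is onto, which holds because cubic polynomials realize arbitrary $1$-jets at two points. For the limits it says that $a\mapsto(X_a(z),DX_a(z)u)$ is onto. This holds because quadratic polynomials realize arbitrary $2$-jets at $z$, and each of $\mathfrak{gl}_n$, $\mathfrak{sl}_n$, $\mathfrak{sp}_n$ sends $u$ to an arbitrary vector.

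By compactness, for small $K_0$ each $\Psi_{z,z'}$ can be completed by a linear map to a diffeomorphism near $a=0$, with uniform $C^2$ bounds on it and on its inverse. Push forward the law of $a$, which is supported in a ball of radius $C\varepsilon$, and integrate out the extra variables. We find that $\Psi_{z,z'}(a)$ has a density bounded by $C\varepsilon^{-2n}$, with Lipschitz constant at most $C\varepsilon^{-2n-1}$ and support of diameter at most $C\varepsilon$. Integrating out the second component gives the bound for $T_az$. Undoing the division by $|z'-z|$ gives the bounds for the pair. For $T_a^{-1}$ the differentials at $K_0=0$, $a=0$ only change sign. \qed

\end{document}
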